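\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem,hyperref}

\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TTT}{\mathcal{T}}
\newcommand{\DDD}{\mathcal{D}}
\newcommand{\NNN}{\mathcal{N}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Reg}{\mathrm{Reg}}
\newcommand{\Sing}{\mathrm{Sing}}
\newcommand{\hpol}{\underline{h}_{\mathrm{pol}}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{thma}{Theorem}
\renewcommand{\thethma}{\Alph{thma}}

\begin{document}

\title[Low complexity of typical maximizing measures]{Low complexity of typical maximizing measures beyond uniform hyperbolicity}
\author{Claude}
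\date{Autonomous unpublished manuscript}

\begin{abstract}
We study maximizing measures of typical H\"older and smooth potentials for flows and diffeomorphisms that are not uniformly hyperbolic. Suppose that averages along closed pseudo-orbits are controlled at a polynomial rate. We prove that, for every $0<r\le\infty$, a prevalent and residual set of $C^r$ potentials has a unique maximizing measure, and this measure has zero entropy. For finite $r$ its orbit complexity is polynomial along a sequence of times. The proof uses neither periodic orbits nor a Ma\~n\'e lemma. It gives the zero entropy form of Bochi's low complexity conjecture for ergodic frame flows in negative curvature, ergodic automorphisms of tori and nilmanifolds, partially hyperbolic flows on irreducible compact quotients of semisimple groups, and all conservative accessible systems with bounded center. For the geodesic flow of any closed rank one manifold of nonpositive curvature, the typical maximizing measure has zero entropy or is carried by the singular set.
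\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a closed smooth manifold. Let $F=(f_t)$ be either the flow of a nowhere vanishing $C^1$ vector field on $X$, or the family of iterates of a $C^1$ diffeomorphism. Write $\mathcal M_F(X)$ for its invariant probability measures, and put
\[
\Lambda(\ph):=\max\{\mu(\ph):\mu\in\mathcal M_F(X)\},\qquad \mu(\ph):=\int\ph\,d\mu ,
\]
for a continuous potential $\ph$. A measure attaining the maximum is called \emph{maximizing}.

Following the experiments of Hunt and Ott \cite{HO}, Bochi \cite{Boc} put forward a general conjecture: if the system is chaotic and $\ph$ is a typical regular function, then the maximizing measure has low complexity. For uniformly hyperbolic maps and generic Lipschitz functions the measure is periodic \cite{Con,HLMXZ}. The proofs rest on shadowing and on the Ma\~n\'e lemma. These tools are not available in the presence of a neutral direction, and such a system may have no periodic orbit at all.

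Liu, Wang and Wu \cite{LWW} recently considered flows with non-uniform structure, including geodesic and frame flows. They bound the entropy of the maximizing measures of a generic \emph{continuous} function by the entropy of the obstructions to specification and expansiveness. Genericity in the $C^0$ topology gives no information on regular potentials, since these form a meagre subset of $C(X,\RR)$.

In this paper we treat regular potentials, in every smoothness class and for both the topological and the probabilistic notion of typicality. For a large class of partially hyperbolic systems we show that the entropy is zero, and we give a polynomial bound on the complexity.

\subsection{General results}

For $0<r\le\infty$, let $C^r(X)$ be the usual space of H\"older or smooth functions. When $r$ is an integer, the space $C^{r-1,1}$ may be used instead, so Lipschitz functions are included. A Borel set $\TTT\subset C^r(X)$ is \emph{prevalent} \cite{HSY} if there is a compactly supported probability $\mathbb P$ on $C^r(X)$ with $\mathbb P\{g:\ph+g\in\TTT\}=1$ for every $\ph$. We say that a property holds for \emph{typical} $\ph$ if it holds on a set that is both prevalent and a dense $G_\delta$.

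Let $\NNN_\mu(t,\eps)$ be the least number of Bowen balls $B_t(x,\eps)$ whose union has $\mu$-measure at least $1-\eps$. For ergodic $\mu$, the exponential growth rate of this number is the entropy $h_\mu(F)$ as $\eps\to0$. In the spirit of slow entropy \cite{KT}, we measure polynomial growth by
\[
\hpol(\mu):=\lim_{\eps\to0}\liminf_{t\to\infty}\frac{\log\NNN_\mu(t,\eps)}{\log t}.
\]
We write $(x,t)$ for the orbit segment $f_{[0,t]}x$, and $S_t\psi(x)$ for the integral of $\psi$ along it.

\begin{definition}\label{def:tame}
Let $G\subset X$ be a Borel set. A \emph{$\delta$-loop in $G$} is a finite cyclic sequence of segments $(x_j,t_j)$ with $t_j\ge1$, with both ends in $G$, and with $d(f_{t_j}x_j,x_{j+1})\le\delta$. The set $G$ is \emph{tame}, with exponent $\kappa>0$, if there is $C$ such that
\begin{equation}\label{eq:tame}
\frac{\sum_jS_{t_j}\psi(x_j)}{\sum_jt_j}\le\Lambda(\psi)+C\Lip(\psi)\,\delta^\kappa
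\end{equation}
for all $\delta\in(0,1)$, all $\delta$-loops in $G$ and all Lipschitz functions $\psi$.
\end{definition}

Tameness concerns averages only. No orbit is required to follow the loop.

\begin{thma}\label{thm:main}
Let $0<r\le\infty$. A typical $\ph\in C^r(X)$ has a unique maximizing measure $\mu$, and the following holds for every tame set $G$.
\begin{enumerate}
\item If $\mu(G)>0$, then $h_\mu(F)=0$.
\item If $G$ is invariant, $\mu(G)=1$ and $r<\infty$, then $\hpol(\mu)$ is finite. It is bounded in terms of $\dim X$, $r$ and the exponent of $G$.
\end{enumerate}
\end{thma}

The next theorem provides systems for which all of $X$ is tame. Suppose that there is a continuous invariant splitting $TX=E^{cs}\oplus E^u$, and constants $C,\lambda>0$ and $b\ge0$, such that
\begin{equation}\label{eq:split}
\|Df_{-t}|_{E^u}\|\le Ce^{-\lambda t},\qquad \|Df_t|_{E^{cs}}\|\le C(1+t)^b\qquad(t\ge0).
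\end{equation}
An invariant probability $\nu$ is \emph{exponentially} (resp.\ \emph{polynomially}) \emph{mixing} if, for some $k$ and all $u,v\in C^k(X)$,
\[
|\nu(u\cdot v\circ f_t)-\nu(u)\nu(v)|\le\vartheta(t)\|u\|_{C^k}\|v\|_{C^k}\qquad(t\ge1),
\]
where $\vartheta(t)=Ce^{-ct}$ (resp.\ $Ct^{-c}$) with $c>0$. A partially hyperbolic system, with $E^{cs}=E^s\oplus E^c$, is \emph{accessible} if any two points are joined by a finite path whose legs lie in strong stable leaves, strong unstable leaves or, for flows, orbits.

\begin{thma}\label{thm:ph}
Suppose that $F$ satisfies \eqref{eq:split} and preserves a smooth positive volume. Assume one of the following:
\begin{enumerate}[label=\upshape{(\alph*)}]
\item the volume is exponentially mixing;
\item $b=0$ and the volume is polynomially mixing;
\item $b=0$ and $F$ is partially hyperbolic and accessible.
\end{enumerate}
Then $X$ is tame. Hence, for every $0<r\le\infty$, a typical $\ph\in C^r(X)$ has a unique maximizing measure $\mu$, with $h_\mu(F)=0$, and with $\hpol(\mu)<\infty$ if $r<\infty$.
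\end{thma}

Case (c) includes every accessible compact group extension of a conservative Anosov diffeomorphism or flow.

\subsection{Application to geodesic, frame and homogeneous flows}

\begin{thma}\label{thm:frame}
Let $M$ be a closed oriented manifold of negative curvature and dimension $n\ge3$ whose frame flow is ergodic. For every $0<r\le\infty$, a typical $C^r$ potential on the frame bundle has a unique maximizing measure $\mu$. It has zero entropy, and $\hpol(\mu)<\infty$ if $r<\infty$.
\end{thma}

The frame flow is ergodic whenever $n$ is odd and different from $7$ \cite{BG}, and for an open and dense set of negatively curved metrics \cite{Br}.

\begin{thma}\label{thm:algebraic}
Let $\mathbf G$ be a connected semisimple Lie group with trivial center and no compact factors, $\mathbf K$ a maximal compact subgroup, and $\Gamma$ an irreducible cocompact lattice. The conclusion of Theorem \ref{thm:frame} holds for:
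\begin{enumerate}
\item every ergodic automorphism of a torus or compact nilmanifold;
\item every flow $x\mapsto xg_t$ on $\Gamma\backslash\mathbf G$, where $(g_t)$ is a one-parameter subgroup and $\Ad(g_1)$ has an eigenvalue off the unit circle;
\item the geodesic flow of $\Gamma\backslash\mathbf G/\mathbf K$, of any rank, when $\Gamma$ is torsion free.
\end{enumerate}
\end{thma}

Periodicity cannot be expected here. If $\mathbf G$ has real rank at least two, the Cartan flow $g_t=\exp(tH)$ has no periodic orbit unless $H$ lies on one of countably many rays, because $\Gamma$ is countable.

Let $\Sing$ denote the singular set of a rank one manifold; its definition is recalled in \S\ref{sec:geodesic}.

\begin{thma}\label{thm:rankone}
Let $M$ be a closed rank one manifold of nonpositive curvature and let $0<r\le\infty$. For the geodesic flow, a typical $\ph\in C^r(SM)$ has a unique maximizing measure $\mu$, and either $\mu$ has zero entropy or $\mu(\Sing)=1$. In particular, the entropy of $\mu$ is at most $h_{\mathrm{top}}(\Sing)$.
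\end{thma}

The last bound was proved in \cite{LWW} for generic continuous functions. That statement follows from Theorem \ref{thm:rankone}, because entropy is upper semicontinuous and smooth functions are $C^0$ dense.

Two questions are left open. We do not decide whether a measure of positive entropy on $\Sing$ can be maximizing for a non-negligible set of potentials. Also, our bounds concern the measure $\mu$, and we do not show that its support has zero topological entropy.

\subsection{Some history}

Morris proved that generic maximizing measures have zero entropy for continuous potentials under specification \cite{Mo10}, and for H\"older potentials over uniformly hyperbolic systems \cite{Mo08}. The second result combines the Ma\~n\'e lemma with the closing lemma of Bressaud and Quas \cite{BQ}, and is a step in Contreras' theorem \cite{Con}. Smooth potentials over analytic expanding circle maps are treated in \cite{GSZ}. Hao, Koval and Li \cite{HKL} proved that zero entropy, and indeed periodicity, is prevalent among Lipschitz functions on subshifts of finite type. Huang, Jenkinson, Xu and Zhang \cite{HJXZ} showed that typical periodicity can fail for beta-shifts, while typical zero entropy holds for all of them.

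Several ingredients of our proof come from earlier work. Random perturbations in a Hilbert cube were used in \cite{BZ,HKL}. Prevalent uniqueness was derived from the convexity of $\Lambda$ by Morris \cite{Mo21}. The principle that a robustly maximizing measure has rigid frequencies goes back to \cite{YH,Bou}, and appears in different forms in \cite{HKL,HJXZ}. The concatenation in Lemma \ref{lem:true} is of the kind used by Marcus \cite{Mar} for toral automorphisms. Case (c) of Lemma \ref{lem:connect} is a quantitative form of Brin's transitivity argument \cite{Br}.

The main new step replaces the search for good periodic orbits. A bound on second differences of $\Lambda$ shows that the two ends of a $\mu$-typical orbit segment, known to high precision, determine the whole segment as a subset of $X$. There are few possible pairs of ends, so there are few typical segments.

\subsection{Organization of the paper}

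Section \ref{sec:prelim} fixes conventions and constructs the typical set of potentials. Theorems \ref{thm:main} and \ref{thm:ph} are proved in Section \ref{sec:proofs}, and the applications in Section \ref{sec:examples}. Two geometric lemmas are proved in the Appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Conventions}

For a diffeomorphism all times are integers, and $S_t\psi=\sum_{0\le s<t}\psi\circ f_s$. Embed $X$ in $\RR^N$ with $N=2\dim X+1$. We use the Euclidean distance $d$, which is bi-Lipschitz equivalent to any Riemannian distance on $X$. Fix $L\ge2$ such that
\begin{equation}\label{eq:L}
\begin{gathered}
\Lip(f_s)\le L\quad(|s|\le1),\qquad d(f_sx,f_{s'}x)\le L|s-s'|,\\
d(x,f_sx)\ge|s|/L\quad(|s|<1).
\end{gathered}
\end{equation}
For a flow, the last inequality is arranged by taking the unit of time small, which we do once and for all. This does not affect Theorems \ref{thm:ph}--\ref{thm:rankone}. The letters $C,c$ denote positive constants that may change from line to line.

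Put $d_t(x,y)=\max_{0\le s\le t}d(f_sx,f_sy)$, and let $B_t(x,\eps)$ be the open $d_t$-ball. We use the standard formula
\begin{equation}\label{eq:maxavg}
\Lambda(\psi)=\lim_{t\to\infty}\frac1t\max_xS_t\psi(x).
\end{equation}
We also use the Brin--Katok formula \cite{BK}: if $\mu$ is ergodic, then
\[
\lim_{\eps\to0}\liminf_{t\to\infty}-\frac1t\log\mu(B_t(x,\eps))=h_\mu(F)\qquad\text{for $\mu$-a.e. }x.
\]

\subsection{Tame sets}

To verify \eqref{eq:tame}, we may assume that $\Lambda(\psi)=0$ and $\Lip(\psi)\le1$. Then $|\psi|\le\operatorname{diam}X$, so it is enough to consider small $\delta$.

\begin{lemma}\label{lem:holder}
Let $G$ be tame with exponent $\kappa$, and let $\psi$ have $\alpha$-H\"older constant at most $H$, where $0<\alpha\le1$. The average of $\psi$ along any $\delta$-loop in $G$ is at most $\Lambda(\psi)+CH\delta^{\kappa\alpha}$.
\end{lemma}

\begin{proof}
Put $\eta=\delta^\kappa$ and $\psi_\eta(x)=\inf_y\{\psi(y)+H\eta^{\alpha-1}d(x,y)\}$. Then $\Lip(\psi_\eta)\le H\eta^{\alpha-1}$ and $0\le\psi-\psi_\eta\le H\eta^\alpha$. Apply \eqref{eq:tame} to $\psi_\eta$.
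\end{proof}

\subsection{The typical set of potentials}

For each large integer $m$, called a \emph{level}, put $\rho=\rho_m=2^{-m}$. Restrict to $X$ a rescaled standard periodic partition of unity of $\RR^N$. This gives smooth functions $g_i=g_{m,i}\ge0$, indexed by $i\in I_m$, with
\[
\sum_ig_i=1,\qquad\operatorname{diam}\operatorname{supp}g_i\le\rho,\qquad\#I_m\le\rho^{-N},\qquad\|g_i\|_{C^k}\le C_k\rho^{-k},
\]
such that at most $2^N$ of them are nonzero at any point.

Put $q_m=\lceil r\rceil+N+2$ if $r<\infty$, and $q_m=\sqrt m$ if $r=\infty$. Let $\sigma=\sigma_m=\rho^{q_m+2N+5}$ and
\[
\Delta_m(\ph):=\frac1\sigma\sum_{i\in I_m}\big(\Lambda(\ph+\sigma g_i)+\Lambda(\ph-\sigma g_i)-2\Lambda(\ph)\big).
\]
Each term is nonnegative, since $\Lambda$ is convex. Call $m$ \emph{good} for $\ph$ if $\Delta_m(\ph)<\rho^{N+4}$. Define
\[
\TTT:=\{\ph\in C^r(X):\text{for infinitely many $k$, all levels $m\in[k,2^k]$ are good}\}.
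\]

\begin{proposition}\label{prop:typical}
The set $\TTT$ is prevalent and is a dense $G_\delta$. Every $\ph\in\TTT$ has a unique, and hence ergodic, maximizing measure.
\end{proposition}

\begin{proof}
The function $\Delta_m$ is continuous, so $\TTT$ is a $G_\delta$. Let $\xi_{m,i}$ be independent and uniformly distributed in $[-\rho_m^{q_m},\rho_m^{q_m}]$. The series $g=\sum_{m,i}\xi_{m,i}g_{m,i}$ converges in $C^r(X)$, uniformly in the coefficients. So its law $\mathbb P$ has compact support.

Fix $\ph$ and all the coefficients except $\xi=\xi_{m,i}$. The function $p(\xi)=\Lambda(\ph+g)$, defined for all real $\xi$, is convex with slopes in $[0,1]$. Its second derivative is thus a positive measure of mass at most $1$, and
\[
\int_\RR\big(p(\xi+\sigma)+p(\xi-\sigma)-2p(\xi)\big)\,d\xi=\sigma^2p''(\RR)\le\sigma^2 .
\]
Summing over $i$ gives $\mathbb E\,\Delta_m(\ph+g)\le\rho^{-N}\sigma\rho^{-q_m}=\rho^{N+5}$. So the level $m$ fails to be good with probability at most $2^{-m}$. By the Borel--Cantelli lemma $\TTT$ is prevalent, and prevalent sets are dense \cite{HSY}.

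Now fix $\ph\in\TTT$ and put
\[
c_i:=\frac{\Lambda(\ph+\sigma g_i)-\Lambda(\ph-\sigma g_i)}{2\sigma}\in[0,1].
\]
If $\mu$ maximizes $\ph$, then $\Lambda(\ph\pm\sigma g_i)\ge\Lambda(\ph)\pm\sigma\mu(g_i)$. It follows that
\begin{equation}\label{eq:ci}
\sum_i|c_i-\mu(g_i)|\le\Delta_m(\ph)/2 .
\end{equation}
Two maximizing measures $\mu,\mu'$ therefore satisfy $\sum_i|\mu(g_i)-\mu'(g_i)|\le\rho^{N+4}$ at every good level. Since the mesh of the partitions tends to zero, $\mu=\mu'$.
\end{proof}

\section{Proofs for Theorems \ref{thm:main} and \ref{thm:ph}}\label{sec:proofs}

\subsection{General setup}\label{sec:setup}

Fix $\ph\in\TTT$, its maximizing measure $\mu$, and a tame set $G$ with exponent $\kappa$. Let $\alpha=\min\{r,1\}$ and $G_t=G\cap f_{-t}G$. Throughout this subsection $m$ is a sufficiently large good level. Put
\[
\omega=\sigma\rho^{2N+4},\qquad A_m=\Big\lceil\frac{q_m+4N+10}{\kappa\alpha}\Big\rceil,\qquad\delta=\rho^{A_m}.
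\]
The functions $\psi_i^\pm=\ph\pm\sigma g_i$ have $\alpha$-H\"older constants bounded independently of $m$ and $i$. Also $\delta^{\kappa\alpha}\le\rho\omega$. By Lemma \ref{lem:holder},
\begin{equation}\label{eq:loops}
\text{the average of $\psi_i^\pm$ along a $\sqrt N(2N+1)\delta$-loop in $G$ is at most $\Lambda(\psi_i^\pm)+\omega$.}
\end{equation}

Consider the grid of half-open cubes of side $(2N+1)\delta$ in $\RR^N$, and its translates by $k\delta(1,\dots,1)$ for $0\le k\le2N$. Two points at distance at most $\delta$ are separated by at most $N$ of these grids, at most one for each coordinate. So for any two such pairs of points, some grid separates neither pair.

Fix a grid and one function $\psi=\psi_i^\pm$. Form a directed graph whose vertices are the cubes meeting $G$. Each segment $(x,t)$ with $t\ge1$ and both ends in $G$ is an edge from the cube of $x$ to the cube of $f_tx$, with weight $S_t\psi(x)-t(\Lambda(\psi)+\omega)$. The weights are bounded above by \eqref{eq:maxavg}, and no cycle has positive weight by \eqref{eq:loops}.

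For $x\in G$, let $U(x)$ be the supremum of the weights of the paths ending at the cube of $x$, including the empty path. It is finite, because cycles can be removed from a path and there are finitely many vertices. By construction,
\[
D(x,t):=U(f_tx)-U(x)-S_t\psi(x)+t(\Lambda(\psi)+\omega)\ge0\qquad(t\ge1,\ x\in G_t).
\]
Moreover, $D$ is additive under concatenation of segments.

\begin{lemma}\label{lem:mean}
For $t\ge1$ we have $\int_{G_t}D(x,t)\,d\mu\le t\big(\Lambda(\psi)+\omega-\mu(\psi)\big)$.
\end{lemma}

\begin{proof}
Let $\bar D(x)$ be the Birkhoff average of the bounded function $1_{G_t}D(\cdot,t)$ under $f_t$. It is enough to bound $\bar D$ almost everywhere by the right-hand side. This is clear if the $f_t$-orbit of $x$ visits $G_t$ with frequency zero.

Otherwise, let $j_0$ and $j_1$ be the first and last indices $j\in[0,n)$ with $f_{jt}x\in G_t$. Then $j_0/n\to0$ and $j_1/n\to1$. By additivity and nonnegativity,
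\[
\sum_{j<n}1_{G_t}(f_{jt}x)\,D(f_{jt}x,t)\le D\big(f_{j_0t}x,(j_1+1-j_0)t\big).
\]
Divide by $n$. Since $U$ is bounded and $\mu$ is ergodic for $F$, the right-hand side then tends to $t(\Lambda(\psi)+\omega-\mu(\psi))$ almost everywhere.
\end{proof}

Let $\DDD(x,t)$ be $\sigma^{-1}$ times the sum of $D(x,t)$ over the $2N+1$ grids and all the functions $\psi_i^\pm$. We call $(x,t)$ \emph{calibrated at level $m$} if
\[
t\ge1,\qquad x\in G_t,\qquad\DDD(x,t)\le\rho^2 .
\]
Calibration passes to subsegments of length at least $1$ with ends in $G$, provided they leave a margin of at least $1$ on each side.

\begin{proposition}\label{prop:calibrated}
For every sufficiently large good level, the following hold.
\begin{enumerate}
\item If $1\le t\le\rho^{-N}$, the set of $x\in G_t$ for which $(x,t)$ is not calibrated has measure at most $\rho$.
\item Let $(x,t)$ and $(y,s)$ be calibrated, with $d(x,y)\le\delta$, $d(f_tx,f_sy)\le\delta$ and $t\le s+\rho^2$. Then every point of $f_{[0,t]}x$ is within $\rho$ of $f_{[0,s]}y$.
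\item Let $(x,t)$ be calibrated, with $d(x,f_tx)\le\delta$. Then the closed $\rho$-neighborhood of $f_{[0,t]}x$ has measure at least $1-\rho$.
\end{enumerate}
\end{proposition}

\begin{proof}
Since $\mu$ maximizes $\ph$, we have $\mu(\psi_i^+)+\mu(\psi_i^-)=2\Lambda(\ph)$. Lemma \ref{lem:mean} gives
\[
\int_{G_t}\DDD(x,t)\,d\mu\le(2N+1)\,t\Big(\Delta_m(\ph)+\frac{2\rho^{-N}\omega}{\sigma}\Big)\le3(2N+1)\,t\rho^{N+4}.
\]
Markov's inequality proves (1).

Fix a grid. Let $U_i^\pm$ and $D_i^\pm$ be the functions associated with $\psi_i^\pm$, and put $u_i=(U_i^+-U_i^-)/2\sigma$. Subtracting the definitions of $D_i^\pm$ gives
\[
S_tg_i(x)-tc_i-\big(u_i(f_tx)-u_i(x)\big)=\frac{D_i^-(x,t)-D_i^+(x,t)}{2\sigma}.
\]
Hence every calibrated segment satisfies
\begin{equation}\label{eq:coboundary}
\sum_i\big|S_tg_i(x)-tc_i-u_i(f_tx)+u_i(x)\big|\le\rho^2/2,
\end{equation}
and each $u_i$ is constant on the cubes of the grid.

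To prove (2), use a grid separating neither $x$ from $y$ nor $f_tx$ from $f_sy$. By \eqref{eq:coboundary} and $0\le c_i\le1$,
\[
S_tg_i(x)\le S_sg_i(y)+(t-s)c_i+\rho^2\le S_sg_i(y)+2\rho^2\qquad\text{for all }i.
\]
Let $p\in f_{[0,t]}x$. We may assume $p\ne f_tx$, since $d(f_tx,f_sy)\le\delta\le\rho$. Choose $i$ with $g_i(p)\ge2^{-N}$. Since $\Lip(g_i)\le C/\rho$ and the speed is bounded, $S_tg_i(x)\ge c\rho>2\rho^2$. Thus $S_sg_i(y)>0$. So $f_{[0,s]}y$ meets the support of $g_i$, which contains $p$ and has diameter at most $\rho$.

To prove (3), use a grid that does not separate $x$ from $f_tx$. Let $J$ be the set of $i$ for which $g_i$ vanishes on $f_{[0,t]}x$. By \eqref{eq:coboundary}, $\sum_{i\in J}tc_i\le\rho^2/2$. By \eqref{eq:ci} and $t\ge1$, it follows that $\sum_{i\in J}\mu(g_i)\le\rho$. Finally, $\sum_{i\in J}g_i=1$ outside the closed $\rho$-neighborhood of the segment.
\end{proof}

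\subsection{Proof of Theorem \ref{thm:main}(1)}

Let $\beta=\mu(G)>0$, fix $\eps\in(0,1)$, and let $m$ tend to infinity through good levels. By the mean ergodic theorem, the average of $\mu(G_t)$ over $t\in[m^2,2m^2]$ tends to $\beta^2$. Choose $t$ in this interval with $\mu(G_t)\ge\beta^2/2$. By Proposition \ref{prop:calibrated}(1), the set $Y$ of points $x$ with $(x,t)$ calibrated has measure at least $\beta^2/3$.

Divide $Y$ into at most $C\delta^{-2N}$ classes, so that within each class both $x$ and $f_tx$ vary by at most $\delta$. Choose a point $y$ in each class. Let $\ell$ be the largest integer with $L^\ell\rho\le\eps$, so that $\ell\ge cm$.

Let $x$ be in the class of $y$, and let $j$ be an integer with $0\le j\le t/\ell$. By Proposition \ref{prop:calibrated}(2), there is $s_j(x)\in[0,t]$ with $d(f_{j\ell}x,f_{s_j(x)}y)\le\rho$. Hence
\[
d_\ell(f_{j\ell}x,f_{s_j(x)}y)\le\eps .
\]
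Cut $[0,t]$ into intervals of length at most $\eps/L$, and record for each $j$ the interval containing $s_j(x)$. Two points with the same class and the same record are at $d_t$-distance at most $3\eps$. So $Y$ is covered by at most
\[
C\delta^{-2N}(Lt/\eps+2)^{t/\ell+1}
\]
sets of $d_t$-diameter at most $3\eps$. The logarithm of this number is
\[
O(mA_m+m\log m)=O(m^{3/2})=o(t).
\]

Suppose that $h=h_\mu(F)>0$. By the Brin--Katok formula, we may choose $\eps$ and a set $Z$ with $\mu(Z)>1-\beta^2/6$, such that $\mu(B_t(x,4\eps))\le e^{-th/2}$ for all $x\in Z$ and all large $t$. Then
\[
\beta^2/6\le\mu(Y\cap Z)\le e^{o(t)-th/2},
\]
which is impossible for large $m$.\qed

\subsection{Proof of Theorem \ref{thm:main}(2)}

Now $G$ is invariant with full measure, and $A=A_m$ does not depend on $m$. Put $K=A+N+1$. We show that $\hpol(\mu)\le4K^2$.

Fix $\eps\in(0,1/4)$. Let $n(\eta)$ be the least number of unit segments $f_{[0,1]}z$ whose union has a closed $\eta$-neighborhood of measure at least $1-\eps$. This function is nonincreasing, and $n(\eta)\le\eta^{-N}$ for small $\eta$.

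If $n(\eta)$ stays bounded as $\eta\to0$, then by compactness some unit segment has positive measure. In that case $\mu$ is periodic and $\hpol(\mu)=0$. So we assume that $n(\eta)\to\infty$.

\smallskip
\emph{Step 1: choice of scales.} Take $k$ large such that all levels in $[k,2^k]$ are good. Put $m_j=kK^{2j}$ and $n_j=n(2^{-m_j})$. If $n_{j+1}>n_j^{2K^2}$ for all $j<J$, then
\[
(2K^2)^J\le\log_2n_J\le NkK^{2J},
\]
so that $2^J\le Nk$. Hence $n_{j+1}\le n_j^{2K^2}$ for some $j\le\log_2(Nk)$. For this $j$, the number $Km_j$ is bounded by a polynomial in $k$. So the levels $m=m_j$ and $Km$ are both good. Write
\[
\eta_0=2^{-m},\qquad\eta_1=\eta_0^K,\qquad\eta_2=\eta_1^K,\qquad t=n(\eta_0)-6 .
\]
Then $t\to\infty$ as $k\to\infty$, and
\begin{equation}\label{eq:doubling}
n(\eta_2)\le(t+6)^{2K^2},\qquad t\eta_1\le\eta_0 .
\end{equation}

Choose points $z_1,\dots,z_{n(\eta_2)}$ realizing $n(\eta_2)$, and let $W$ be the closed $\eta_2$-neighborhood of $\bigcup_jf_{[0,1]}z_j$. Let $Y$ be the set of $x\in G$ such that $x\in W$, $f_tx\in W$, and the segment $f_{[-3,t+3]}x$ is calibrated at both levels $m$ and $Km$. By Proposition \ref{prop:calibrated}(1), $\mu(Y)\ge1-3\eps$ for large $k$.

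\smallskip
\emph{Step 2: there are no close returns.} We claim that, for $y\in Y$ and $s,s'\in[-2,t+2]$,
\begin{equation}\label{eq:noreturn}
d(f_sy,f_{s'}y)\le\eta_0^A\quad\Longrightarrow\quad|s-s'|\le L\,d(f_sy,f_{s'}y).
\end{equation}
If $|s-s'|<1$, this follows from \eqref{eq:L}. If $|s-s'|\ge1$, the segment between $f_sy$ and $f_{s'}y$ is calibrated at level $m$, and its ends are $\eta_0^A$-close. It is covered by $t+4$ unit segments. Proposition \ref{prop:calibrated}(3) then gives $n(\eta_0)\le t+4$, contradicting the choice of $t$.

\smallskip
\emph{Step 3: the ends determine the segment.} For $x\in Y$, choose indices $j,j'$ and times $v,v'\in[0,1]$ with
\[
d(f_{-v}x,z_j)\le L\eta_2,\qquad d(f_{t-v'}x,z_{j'})\le L\eta_2 .
\]
Associate with $x$ the segment $f_{[-v,t-v']}x$, which is calibrated at level $Km$. Divide $Y$ into at most $n(\eta_2)^2$ classes according to $(j,j')$. Within a class, corresponding ends of the associated segments are at distance at most $2L\eta_2\le\eta_1^A$.

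In each class, choose a point $y$ whose associated segment has length within $\eta_1^2$ of the supremum over the class. Let $x$ be in the class of $y$. By Proposition \ref{prop:calibrated}(2) at level $Km$, there are times $s_0,\dots,s_{t-1}\in[-1,t]$ with $d(f_ix,f_{s_i}y)\le\eta_1$. Consequently
\[
d(f_{s_i+1}y,f_{s_{i+1}}y)\le(L+1)\eta_1\le\eta_0^A .
\]
By \eqref{eq:noreturn}, $|s_{i+1}-s_i-1|\le2L^2\eta_1$. Summing and using \eqref{eq:doubling}, we get
\[
|s_i-s_0-i|\le2L^2\eta_0\qquad(0\le i\le t-1).
\]
In particular $s_0\in[-1,2]$, and by \eqref{eq:L},
\[
d_t(x,f_{s_0}y)\le L\eta_1+2L^3\eta_0<\eps
\]
for large $k$. Letting $s$ range over an $(\eps/L)$-net of $[-1,2]$, we cover the class by at most $C/\eps$ balls $B_t(f_sy,3\eps)$. With \eqref{eq:doubling}, this gives
\[
\NNN_\mu(t,3\eps)\le C\eps^{-1}(t+6)^{4K^2}
\]
along a sequence $t\to\infty$. Hence $\hpol(\mu)\le4K^2$.\qed

\subsection{Proof of Theorem \ref{thm:ph}}

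Assume the hypotheses of Theorem \ref{thm:ph}. We first show that pseudo-orbits are traced for a polynomially long time. We then show that maximal averages along true orbits converge to $\Lambda$ at a polynomial rate. The following local product property is proved in the Appendix.

\begin{lemma}\label{lem:product}
After decreasing $\lambda$, there are $C_0\ge1$ and $\delta_0>0$ with the following property. If $d(x,y)\le\delta_0$, there is $z\in X$ such that, for all $s\ge0$,
\[
d(f_{-s}z,f_{-s}x)\le C_0e^{-\lambda s}d(x,y),\qquad d(f_sz,f_sy)\le C_0(1+s)^bd(x,y).
\]
\end{lemma}

\begin{lemma}\label{lem:connect}
There is $a>0$ with $3ab<1$ such that the following holds. For all $x,y\in X$ and $\eps\in(0,1)$, there are $w\in X$ and $s\in[0,C\eps^{-a}]$ with $d(w,x)\le\eps$ and $d(f_sw,y)\le\eps$.
\end{lemma}

\begin{proof}
In cases (a) and (b), take nonnegative bump functions supported in the $\eps$-balls about $x$ and $y$, with integrals at least $c\eps^N$ and $C^k$ norms at most $C\eps^{-k}$. Their correlation at time $s$ is positive as soon as $\vartheta(s)<c\eps^{2N+2k}$. In case (a) this allows any $a>0$. In case (b) it allows some $a$, and $b=0$.

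In case (c), there is $R$ such that any two points are joined by at most $R$ legs of length at most $R$. Indeed, the points reached from a fixed point by such paths form a compact set, which has interior for some $R$ by Baire's theorem. Every point is joined to this interior by a path, the path persists for nearby points, and $X$ is compact.

Let $\eps$ be small. Choose an integer $n$ with $R\le n\le C\log(1/\eps)$, such that $f_n$ and $f_{-n}$ shrink stable and unstable legs, respectively, to size at most $\eps$. Write $p\rightsquigarrow p'$ if $p$ is joined to $p'$ by a pseudo-orbit of duration at most $\eps^{-C}$, with a bounded number of jumps, each of size at most $\eps$.

We have $f_np\rightsquigarrow p$ for every $p$. To see this, note that the ball $B=B(p,\eps L^{-n})$ has volume at least $\eps^C$. So there are $p'\in B$ and $1\le j\le\eps^{-C}$ with $f_{jn}p'\in B$. Jump from $f_np$ to $f_np'$, follow the orbit to $f_{jn}p'$, and jump to $p$.

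If $p,p'$ are the ends of a stable leg, then $p\rightsquigarrow f_np\rightsquigarrow f_np'\rightsquigarrow p'$. If they are the ends of an unstable leg, then $p\rightsquigarrow f_{-n}p\rightsquigarrow f_{-n}p'\rightsquigarrow p'$. For an orbit leg, $p\rightsquigarrow f_{-n}p\rightsquigarrow p'$. Thus $x\rightsquigarrow y$.

Since $b=0$, Lemma \ref{lem:product} removes the jumps one at a time, each removal multiplying the errors by a bounded factor. We obtain an orbit segment of duration at most $\eps^{-C}$ from the $C\eps$-ball about $x$ to the $C\eps$-ball about $y$. Rescaling $\eps$ finishes the proof.
\end{proof}

\begin{lemma}\label{lem:trace}
Let $p:\RR\to X$ be a concatenation of orbit segments of length at least $1$, with jumps of size at most $\delta$, where $\delta$ is small. For every $\ell\ge1$ there is $x\in X$ with
\[
d(f_sx,p(s))\le C\ell^{b+1}\delta\qquad(0\le s\le\ell).
\]
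\end{lemma}

\begin{proof}
Choose an integer $T$ with $C_0e^{-\lambda T}\le1/2$, and put $p_k=p(kT)$. There is $C_1$ such that $d(f_sp_k,p(kT+s))\le C_1\delta$ for $0\le s\le T$.

Let $n=\lceil\ell/T\rceil$ and $x_n=p_n$. Suppose that $x_{k+1}$ has been defined, with $d(x_{k+1},p_{k+1})\le C_1\delta$. Then $d(f_Tp_k,x_{k+1})\le2C_1\delta$. Apply Lemma \ref{lem:product} to the pair $(f_Tp_k,x_{k+1})$ to obtain $z$, and put $x_k=f_{-T}z$. Then $d(x_k,p_k)\le C_1\delta$, so the induction continues. Moreover,
\[
d(f_{T+s}x_k,f_sx_{k+1})\le2C_0C_1(1+s)^b\delta\qquad(s\ge0).
\]
Adding at most $n$ such errors shows that $x=x_0$ has the required property.
\end{proof}

\begin{lemma}\label{lem:true}
There is $\kappa_1>0$ such that $S_\ell\psi(x)\le C\ell^{1-\kappa_1}$ for all $x\in X$ and $\ell\ge1$, whenever $\Lambda(\psi)=0$ and $\Lip(\psi)\le1$.
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. Put $\eps=\ell^{-1/(2a)}$. We construct an orbit that follows $(x,\ell)$ infinitely many times.

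Start with $y_1=x$ and $T_1=\ell$. Given $y_n$ and $T_n$, put $u=f_{T_n}y_n$. Lemma \ref{lem:connect} gives $w$ and $s\le C\eps^{-a}$ with $d(w,u)\le\eps$ and $d(f_sw,x)\le\eps$. Apply Lemma \ref{lem:product} to $(u,w)$ to obtain $z$. Then
\[
d(f_sz,x)\le\eps_1:=C\eps^{1-ab}.
\]
Apply Lemma \ref{lem:product} again, to $(f_sz,x)$, to obtain $z'$. Define $y_{n+1}=f_{-T_n-s}z'$ and $T_{n+1}=T_n+s+\ell$.

On $[T_{n+1}-\ell,T_{n+1}]$, the orbit of $y_{n+1}$ follows $(x,\ell)$ within $C\ell^b\eps_1$. At time $T_n-v$, for $v\ge0$, it is within $Ce^{-\lambda v}\eps_1$ of the orbit of $y_n$. The latter corrections are summable, since $T_{n+1}-T_n\ge1$. So $y_n$ converges to a point $y$ whose orbit follows $(x,\ell)$ within $C\ell^b\eps_1$ on every interval $[T_n-\ell,T_n]$. Therefore
\[
S_{T_n}\psi(y)\ge n\big(S_\ell\psi(x)-C\ell^{b+1}\eps_1-C\eps^{-a}\big).
\]
By \eqref{eq:maxavg}, the left-hand side is at most $o(n)$. It follows that
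\[
S_\ell\psi(x)\le C\big(\ell^{\,1-(1-3ab)/(2a)}+\ell^{1/2}\big),
\]
and $3ab<1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ph}]
Let $\Lambda(\psi)=0$ and $\Lip(\psi)\le1$, and let $\delta$ be small. Repeat a $\delta$-loop periodically, and cut the resulting pseudo-orbit into pieces of duration $\ell=\lceil\delta^{-1/(2b+2)}\rceil$. By Lemmas \ref{lem:trace} and \ref{lem:true}, the average of $\psi$ on each piece is at most
\[
C(\ell^{b+1}\delta+\ell^{-\kappa_1})\le C\big(\delta^{1/2}+\delta^{\kappa_1/(2b+2)}\big).
\]
The same bound holds for the average along the loop. So $X$ is tame, and Theorem \ref{thm:main} applies with $G=X$.
\end{proof}

\section{Examples and applications}\label{sec:examples}

\subsection{Geodesic flows}\label{sec:geodesic}

Let $M$ be a closed manifold of nonpositive curvature, with universal cover $\widetilde M$. A unit vector is \emph{regular} if its geodesic carries no nonzero perpendicular parallel Jacobi field. The regular vectors form an open invariant set $\Reg\subset SM$, with complement $\Sing$. The manifold has rank one if $\Reg\ne\emptyset$; see \cite{BCFT} for background.

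The distance from a geodesic to a line is a convex function. The next lemma, proved in the Appendix, makes this convexity uniform near regular vectors.

\begin{lemma}\label{lem:repel}
Let $G\subset\Reg$ be compact. There are $T,c>0$ with the following property. Let $\gamma$ be a geodesic in $\widetilde M$ such that $\dot\gamma(0)$ projects into $G$, and let $\mathcal L$ be any complete geodesic line. Then $u(s)=\dist(\gamma(s),\mathcal L)$ satisfies
\[
\max\{u(T),u(-T)\}\ge u(0)+c\min\{u(0),1\}.
\]
\end{lemma}

\begin{proposition}\label{prop:regular}
Every compact set $G\subset\Reg$ is tame, with exponent $1$.
\end{proposition}

\begin{proof}
Lift a $\delta$-loop in $G$, with $\delta$ small, to a bi-infinite chain of geodesic segments in $\widetilde M$. Some deck transformation $\tau$ shifts the chain by one period. Let $\mathcal L$ be an axis of $\tau$ if $\tau\ne\mathrm{id}$, and any line otherwise.

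The distance to $\mathcal L$ is periodic along the chain and convex on each segment. So it attains its maximum $D$ at an end of some segment. Extend that segment to a geodesic $\gamma$, with $\gamma(0)$ at this end. There are boundedly many jumps within time $T$, so $\gamma(\pm T)$ lies within $C\delta$ of the chain. Lemma \ref{lem:repel} gives
\[
D+c\min\{D,1\}\le D+C\delta ,
\]
and hence $D\le C\delta$.

Project the ends of each segment to $\mathcal L$. The $j$-th segment, of length $t_j\ge1$, corresponds to a segment of $\mathcal L$ of length $t_j+O(\delta)$. By convexity, the two segments are $O(\delta)$-close under linear parametrization, and so are their unit tangent vectors. Consecutive projected segments thus have the same orientation, and the gaps or overlaps between them are $O(\delta)$.

It follows that $\tau$ translates $\mathcal L$ by $(1+O(\delta))\sum_jt_j$, and in particular $\tau\ne\mathrm{id}$. If $\Lambda(\psi)=0$ and $\Lip(\psi)\le1$, the integrals of $\psi$ along the loop and along the closed geodesic $\mathcal L/\langle\tau\rangle$ differ by at most $C\delta\sum_jt_j$. The second integral is nonpositive, which proves \eqref{eq:tame}.
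\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rankone}]
Let $\ph\in\TTT$ have maximizing measure $\mu$. If $\mu(\Sing)<1$, some compact subset of $\Reg$ has positive measure. By Proposition \ref{prop:regular} and Theorem \ref{thm:main}(1), $\mu$ has zero entropy. If $\mu(\Sing)=1$, the variational principle bounds the entropy by $h_{\mathrm{top}}(\Sing)$.
\end{proof}

\subsection{Frame flows}

The frame flow of an oriented $n$-manifold transports positively oriented orthonormal frames along the geodesic of their first vector. It is an $SO(n-1)$-extension of the geodesic flow and preserves a smooth volume.

\begin{proof}[Proof of Theorem \ref{thm:frame}]
In negative curvature the frame flow is partially hyperbolic. Its center bundle is spanned by the flow direction and the fibers, and the derivative acts on it isometrically \cite{BP}. So \eqref{eq:split} holds with $b=0$. Ceki\'c and Lefeuvre \cite[Corollary 4.1.4]{CL} proved that, for $n\ge3$, an ergodic frame flow is rapidly mixing: correlations of smooth functions decay faster than every power of time. In particular it is polynomially mixing, and Theorem \ref{thm:ph}(b) applies.
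\end{proof}

\subsection{Algebraic systems}

\begin{proof}[Proof of Theorem \ref{thm:algebraic}]
In cases (1) and (2), the derivative of $f_1$ is a constant linear map in an invariant framing. Let $E^u$ be the sum of its generalized eigenspaces for eigenvalues of modulus greater than one, and let $E^{cs}$ be the sum of the others. Then \eqref{eq:split} holds, with $b$ bounded by the size of the Jordan blocks.

In case (1), the Haar measure is exponentially mixing by \cite{GS}. In case (2), every simple factor of $\mathbf G$ acts on $L^2_0(\Gamma\backslash\mathbf G)$ with a spectral gap; see \cite{KS} and its introduction. Matrix coefficients of smooth functions of mean zero therefore decay exponentially in $\dist(g,e)$ \cite[\S3]{KM}. The eigenvalue assumption gives $\dist(g_t,e)\ge ct$, so the flow is exponentially mixing. Theorem \ref{thm:ph}(a) applies in both cases.

In case (3), the unit tangent bundle is a disjoint union of closed invariant submanifolds
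\[
Z_H=\Gamma\backslash\mathbf G/\mathbf K_H .
\]
Here $H$ ranges over the unit vectors of a closed Weyl chamber, and $\mathbf K_H$ is the centralizer of $H$ in $\mathbf K$. The geodesic flow acts on $Z_H$ by right translation by $\exp(tH)$. It inherits \eqref{eq:split} and exponential mixing from case (2), so $Z_H$ is tame for the restricted flow.

Passing from $Z_H$ to the whole unit tangent bundle can only increase $\Lambda(\psi)$. So $Z_H$ is also tame as a subset of the unit tangent bundle. Every ergodic measure is carried by a single $Z_H$, and we apply Theorem \ref{thm:main} with $G=Z_H$.
\end{proof}

\section{Appendix: Proofs of two geometric lemmas}

\begin{proof}[Proof of Lemma \ref{lem:product}]
By \eqref{eq:split}, the splitting is dominated. So there are local strong unstable discs $W^u_{\mathrm{loc}}(x)$, tangent to $E^u$ and continuous in the $C^1$ topology, which are uniformly exponentially contracted in backward time \cite{HPS}.

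Near $x$, choose $C^1$ coordinates $(p,q)$, with uniform bounds, in which $W^u_{\mathrm{loc}}(x)=\{p=0\}$ and $E^{cs}$ is given by $dq=\Theta(p,q)\,dp$. Here $\Theta$ is continuous and uniformly bounded. By Peano's theorem, the straight path from $p(y)$ to $0$ lifts to a curve tangent to $E^{cs}$ that starts at $y$. This curve has length at most $Cd(x,y)$ and ends at a point $z\in W^u_{\mathrm{loc}}(x)$.

The first estimate follows from the backward contraction of $W^u_{\mathrm{loc}}(x)$. The second follows by applying \eqref{eq:split} to the length of the curve.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:repel}]
By compactness, there is $T_0$ such that no geodesic with initial vector in $G$ has a nonzero perpendicular parallel Jacobi field on $[-T_0,T_0]$. Put $T=2T_0$.

Suppose that the lemma fails for this $T$. Then for each $n\ge2$ there are $\gamma$ and $\mathcal L$ with $D:=u(0)>0$ and
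\[
u(\pm T)\le D+\eta,\qquad\text{where }\eta=\min\{D,1\}/n .
\]
By convexity, $|u-D|\le\eta$ on $[-T,T]$. Thus $u$ is positive and differentiable there, and $|u'(T_0)|\le2\eta/T_0$.

Let $\zeta_\pm:[0,1]\to\widetilde M$ be the geodesics from $\gamma(\pm T_0)$ to their nearest points on $\mathcal L$. By the first variation formula, the angle between $\zeta_+$ and $\gamma$ tends to $\pi/2$ as $n\to\infty$.

Let $\gamma_\theta:[-T_0,T_0]\to\widetilde M$ be the geodesic from $\zeta_-(\theta)$ to $\zeta_+(\theta)$, and let $J_\theta=\partial_\theta\gamma_\theta$. Norms of Jacobi fields are convex, so $|J_\theta|\le D+\eta$. Since $\gamma_1$ lies in $\mathcal L$,
\[
D\le\int_0^1|J_\theta(0)|\,d\theta .
\]
The nonnegative function $D+\eta-|J_\theta(0)|$ of $\theta$ therefore has integral at most $\eta$. So there is $\theta\le n^{-1/2}/\max\{D,1\}$ with
\[
|J_\theta(0)|\ge D(1-n^{-1/2}).
\]
For this $\theta$, the geodesic $\gamma_\theta$ is within $2n^{-1/2}$ of $\gamma$.

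Apply deck transformations and pass to a subsequence. The fields $J_\theta/D$ converge to a Jacobi field $J$ along a geodesic whose initial vector projects into $G$. It satisfies $|J|\le1$ on $[-T_0,T_0]$ and $|J(0)|=1$, and $J(T_0)$ is perpendicular to the geodesic.

In nonpositive curvature, $(|J|^2)''\ge2|J'|^2$. So $|J|^2$ is a convex function with an interior maximum. It is therefore constant, and $J'=0$. This contradicts the choice of $T_0$.
\end{proof}

\begin{thebibliography}{HLMXZ}

\bibitem[Boc]{Boc} J. Bochi, \emph{Ergodic optimization of Birkhoff averages and Lyapunov exponents}, Proceedings of the International Congress of Mathematicians, Rio de Janeiro, 2018.

\bibitem[BZ]{BZ} J. Bochi and Y. Zhang, \emph{Ergodic optimization of prevalent super-continuous functions}, Int. Math. Res. Not. (2016).

\bibitem[Bou]{Bou} T. Bousch, \emph{Nouvelle preuve d'un th\'eor\`eme de Yuan et Hunt}, Bull. Soc. Math. France 136 (2008).

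\bibitem[BQ]{BQ} X. Bressaud and A. Quas, \emph{Rate of approximation of minimizing measures}, Nonlinearity 20 (2007).

\bibitem[Br]{Br} M. Brin, \emph{Topological transitivity of one class of dynamical systems and flows of frames on manifolds of negative curvature}, Funct. Anal. Appl. 9 (1975).

\bibitem[BG]{BG} M. Brin and M. Gromov, \emph{On the ergodicity of frame flows}, Invent. Math. 60 (1980).

\bibitem[BK]{BK} M. Brin and A. Katok, \emph{On local entropy}, Geometric Dynamics, Lecture Notes in Math. 1007, Springer, 1983.

\bibitem[BP]{BP} M. Brin and Ya. Pesin, \emph{Partially hyperbolic dynamical systems}, Izv. Akad. Nauk SSSR Ser. Mat. 38 (1974).

\bibitem[BCFT]{BCFT} K. Burns, V. Climenhaga, T. Fisher and D. J. Thompson, \emph{Unique equilibrium states for geodesic flows in nonpositive curvature}, Geom. Funct. Anal. 28 (2018).

\bibitem[CL]{CL} M. Ceki\'c and T. Lefeuvre, \emph{Semiclassical analysis on principal bundles}, arXiv:2405.14846.

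\bibitem[Con]{Con} G. Contreras, \emph{Ground states are generically a periodic orbit}, Invent. Math. 205 (2016).

\bibitem[GSZ]{GSZ} R. Gao, W. Shen and R. Zhang, \emph{Typicality of periodic optimization over an expanding circle map}, preprint, 2025.

\bibitem[GS]{GS} A. Gorodnik and R. Spatzier, \emph{Exponential mixing of nilmanifold automorphisms}, J. Anal. Math. 123 (2014).

\bibitem[HKL]{HKL} Z. Hao, I. Koval and Z. Li, \emph{Prevalence of the periodicity of maximizing measures}, arXiv:2611.34744.

\bibitem[HPS]{HPS} M. Hirsch, C. Pugh and M. Shub, \emph{Invariant manifolds}, Lecture Notes in Math. 583, Springer, 1977.

\bibitem[HJXZ]{HJXZ} W. Huang, O. Jenkinson, L. Xu and Y. Zhang, \emph{Beta-shifts without typical periodic optimization}, arXiv:2610.03619.

\bibitem[HLMXZ]{HLMXZ} W. Huang, Z. Lian, X. Ma, L. Xu and Y. Zhang, \emph{Ergodic optimization theory for a class of typical maps}, J. Eur. Math. Soc. (2025).

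\bibitem[HO]{HO} B. Hunt and E. Ott, \emph{Optimal periodic orbits of chaotic systems}, Phys. Rev. Lett. 76 (1996).

\bibitem[HSY]{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992).

\bibitem[KT]{KT} A. Katok and J.-P. Thouvenot, \emph{Slow entropy type invariants and smooth realization of commuting measure-preserving transformations}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem[KS]{KS} D. Kelmer and P. Sarnak, \emph{Strong spectral gaps for compact quotients of products of $\mathrm{PSL}(2,\RR)$}, J. Eur. Math. Soc. 11 (2009).

\bibitem[KM]{KM} D. Kleinbock and G. Margulis, \emph{Logarithm laws for flows on homogeneous spaces}, Invent. Math. 138 (1999).

\bibitem[LWW]{LWW} Q. Liu, T. Wang and W. Wu, \emph{Maximal measures for flows with nonuniform structure}, arXiv:2602.06428.

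\bibitem[Mar]{Mar} B. Marcus, \emph{A note on periodic points for ergodic toral automorphisms}, Monatsh. Math. 89 (1980).

\bibitem[Mo08]{Mo08} I. D. Morris, \emph{Maximizing measures of generic H\"older functions have zero entropy}, Nonlinearity 21 (2008).

\bibitem[Mo10]{Mo10} I. D. Morris, \emph{Ergodic optimization for generic continuous functions}, Discrete Contin. Dyn. Syst. 27 (2010).

\bibitem[Mo21]{Mo21} I. D. Morris, \emph{Prevalent uniqueness in ergodic optimisation}, Proc. Amer. Math. Soc. 149 (2021).

\bibitem[YH]{YH} G. Yuan and B. Hunt, \emph{Optimal orbits of hyperbolic systems}, Nonlinearity 12 (1999).

\end{thebibliography}

\end{document}
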